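\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral multipliers for the $\dbar$-Neumann Laplacian]{Spectral multipliers for the $\dbar$-Neumann Laplacian\\ on strongly pseudoconvex domains}
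\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Box$ be the $\dbar$-Neumann Laplacian of a smoothly bounded strongly pseudoconvex domain in $\C^n$.
We show that $F(\Box)$ is bounded on $L^p$, $1<p<\infty$, whenever $F$ satisfies a scale-invariant H\"older condition of order $s>2n\,|1/p-1/2|$, and that this threshold is optimal for every $p$.
The critical index is therefore $n$, half the topological dimension.
The theorem lies outside Calder\'on--Zygmund theory: the imaginary powers of $\Box$ are not of weak type $(1,1)$, and the heat semigroup is not uniformly bounded on $L^1$.
The proof rests on commutator estimates and uses no symmetry of the domain.
\end{abstract}

\maketitle

\section{Introduction}

The Cauchy--Riemann complex on a domain $\Omega$ in $\C^n$ leads to two basic nonelliptic problems.
One concerns the Kohn Laplacian $\Box_b$, which lives on the boundary.
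The other, which is the subject of this paper, concerns the $\dbar$-Neumann Laplacian
\[
\Box=\dbar\dbar^*+\dbar^*\dbar=D^2,\qquad D=\dbar+\dbar^* ,
\]
acting on forms in $\Omega$.
It is the ordinary Laplacian on each coefficient, but its boundary conditions are not coercive, except in top degree.
Throughout, $n\ge2$ and $\Omega$ is a bounded strongly pseudoconvex domain with $C^\infty$ boundary.
We treat all degrees together, and write $\Box_q$ for the restriction of $\Box$ to $(0,q)$-forms.

Both $D$ and $\Box$ are self-adjoint on $L^2$, so $F(D)$ and $F(\Box)$ are defined for every bounded Borel function $F$.
The multiplier problem asks how smooth $F$ must be for these operators to be bounded on $L^p$.
Fix a nonzero $\eta\in C_c^\infty((1,2))$, let $C^s$ be the H\"older space of order $s$ on $\R$, and put
\begin{equation}\label{eq:cond}
\|F\|_{(s)}=|F(0)|+\sup_{t\in\R\setminus\{0\}}\|F(t\,\cdot)\,\eta\|_{C^s}.
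\end{equation}
For the Laplacian on $\R^d$, a condition of this kind of order $s>d/2$ gives boundedness on all $L^p$ with $1<p<\infty$ \cite{H}, and $d/2$ cannot be lowered.
One calls $d/2$ the \emph{critical index}.
The same index governs elliptic operators on closed manifolds \cite{SS} and the Dirichlet Laplacian \cite{Xu}.

For subelliptic operators, Gaussian bounds for the heat kernel yield a theorem with half the \emph{homogeneous} dimension as index \cite{DOS}.
Hebisch \cite{He} and M\"uller and Stein \cite{MS} discovered that on the Heisenberg group half the \emph{topological} dimension is enough.
No smaller index is ever possible for a sub-Laplacian \cite{MMN}, and the same value has since been reached in a number of cases, nearly all of them with much symmetry; see \cite{CS,MM,HY} and the references there.
For the Kohn Laplacian on the sphere in $\C^n$, the sharp index $n-1/2$ was found by Casarino, Cowling, Martini and Sikora \cite{CCMS} in the subelliptic degrees, and by Martini \cite{Ma} in the other two.
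Street \cite{St} proved a theorem with a larger index on pseudoconvex boundaries of finite type in $\C^2$.

For $\Box$, there are sharp $L^p$ estimates for the inverse \cite{GS,BGS}, and the asymptotics of the eigenvalues and of the heat kernel are known \cite{Me,BeS}.
However, we know of no spectral multiplier theorem, with any index, even on the ball.
The difficulty is that two geometries are present at once.
Besides the euclidean waves of frequency $\lambda$, the spectrum of $\Box$ near $\lambda^2$ contains boundary states, which decay like $e^{-\tau\delta}$ at distance $\delta$ from the boundary, for all $\tau$ between $\lambda$ and $\lambda^2$.
Because of them, the pointwise bounds at the boundary are those of a space of dimension $2n+2$.
Our main result shows that $\Box$ nevertheless has the same threshold as the Laplacian on $\R^{2n}$.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a smoothly bounded strongly pseudoconvex domain in $\C^n$.
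Suppose that $1<p<\infty$ and $s>2n\,|1/p-1/2|$.
Then
\begin{equation}\label{eq:main}
\|F(D)\|_{L^p\to L^p}+\|F(\Box)\|_{L^p\to L^p}\le C\,\|F\|_{(s)}
\end{equation}
for all $F:\R\to\C$, where $C$ depends only on $\Omega$, $p$, $s$ and $\eta$.
In particular, a condition of order $n$ suffices for all $p$ in $(1,\infty)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose that $1<p<\infty$.
\begin{enumerate}[(i)]
\item The Bochner--Riesz means $(1-t\Box)_+^\alpha$ are bounded on $L^p$, uniformly in $t>0$, when $\alpha>2n\,|1/p-1/2|$.
\item $\Box$ has a bounded holomorphic functional calculus on $L^p$ in every sector around $\R_+$.
\item $\|\Box^{1/2}u\|_p\simeq\|\dbar u\|_p+\|\dbar^*u\|_p$ for all $(0,q)$-forms $u$ in the domain of $D$.
\end{enumerate}
\end{corollary}

Taking $F=\one_{\{0\}}$ in Theorem \ref{thm:main} also recovers the $L^p$ boundedness of the Bergman projection \cite{PS}.
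The next result shows that the index is optimal and that, in contrast with \cite{CCMS}, the usual endpoint statements at $p=1$ are false.

\begin{theorem}\label{thm:sharp}
Suppose that $1\le q\le n-1$.
\begin{enumerate}[(i)]
\item If $s<2n\,|1/p-1/2|$, then no estimate $\|F(\Box_q)\|_{L^p\to L^p}\le C\|F\|_{(s)}$ holds.
\item The operators $e^{-t\Box_q}$, $0<t<1$, are not uniformly bounded on $L^1$.
\item If $\gamma\in\R\setminus\{0\}$, then $\Box_q^{i\gamma}$ is not of weak type $(1,1)$.
\end{enumerate}
\end{theorem}

By (ii), the heat kernel has no Gaussian bound with respect to any metric for which Lebesgue measure is doubling.
So the general theorems of \cite{CS,DOS} do not apply.

We should point out one limitation.
The theorem of \cite{CCMS} is stated with the $L^2$ Sobolev norm $H^s$ in place of $C^s$ in \eqref{eq:cond}.
Theorem \ref{thm:main} covers that condition when $s>n+1/2$, but we do not decide whether $s>n$ is enough for it.
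Accordingly, we do not claim that the exponent in Corollary \ref{cor:main}(i) is optimal.

As in \cite{He,CS,CCMS}, the index is lowered by means of weighted Plancherel estimates.
There these come from representation theory; here they come from two commutators.
The first involves a tangential vector field of the kind used by Boas and Straube \cite{BoS}.
It shows that the wave group $e^{itD}$ is bounded on $H^1$ with linear growth in $t$, so that boundary states stay in their boundary layer.
The second involves the complex normal coordinate $w$.
Since $w$ is holomorphic, $[D,w]$ sees to first order only the normal component of a form, and this component satisfies a Dirichlet condition.
In place of Calder\'on--Zygmund theory we use square functions, as in \cite{KW}, and a maximal operator of flag type, as in \cite{MRS}.
The Littlewood--Paley inequality for $D$ is obtained by interpolation from those for two simpler operators, an idea that we take from \cite{KKW}.

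The paper is arranged as follows.
Section 2 reduces Theorem \ref{thm:main} to two vector-valued inequalities.
Section 3 recalls the basic facts about $D$ and treats the first commutator, and Section 4 contains pointwise estimates near the boundary.
The two inequalities are proved in Sections 5 and 6.
Theorem \ref{thm:sharp} is proved in Section 7.

\section{An abstract multiplier theorem}

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_p$ for the $L^p$ norm.
The notation $A\lesssim B$ means that $A\le CB$ for some constant $C$, and $A\simeq B$ means that $A\lesssim B\lesssim A$.
In sums, $\lambda$ and $R$ run over $1,2,4,\dots$.

Let $\cE_T$ be the space of Schwartz functions $m(\mu)=\int\hat m(t)e^{it\mu}\,dt$ with $\supp\hat m\subseteq[-T,T]$.
For $\lambda,R\ge1$, we say that $\phi$ is \emph{$(\lambda,R)$-admissible} if
\[
\phi\in\cE_{R/\lambda},\qquad \phi(0)=0,\qquad |\phi(\mu)|\le C_M(1+|\mu|/\lambda)^{-M}\quad\text{for all }M .
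\]
Constants in estimates may depend on the numbers $C_M$, but not otherwise on $\phi$, $\lambda$ or $R$.

\begin{theorem}\label{thm:abstract}
Let $D$ be a self-adjoint operator on vector-valued $L^2$ functions on a finite measure space, and let $d>0$.
Assume the following.
\begin{enumerate}[(i)]
\item The spectral subspace of $D$ for $\{0<|\mu|\le1\}$ is finite-dimensional and consists of bounded functions.
\item If $2<p<\infty$, $\eps>0$, $R\ge1$, and $\phi_\lambda$ is $(\lambda,R)$-admissible for each $\lambda$, then
\[
\Bigl\|\Bigl(\sum_\lambda|\phi_\lambda(D)f_\lambda|^2\Bigr)^{1/2}\Bigr\|_p\lesssim R^{d/2+\eps}\Bigl\|\Bigl(\sum_\lambda|f_\lambda|^2\Bigr)^{1/2}\Bigr\|_p .
\]
\item If $1<p<\infty$, $\psi\in\cE_1$ and $\psi(0)=\psi'(0)=0$, then
\[
\Bigl\|\Bigl(\sum_\lambda|\psi(D/\lambda)f|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\|f\|_p .
\]
\end{enumerate}
Then $\|F(D)\|_{L^p\to L^p}\lesssim\|F\|_{(s)}$ whenever $1<p<\infty$ and $s>d\,|1/p-1/2|$.
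\end{theorem}

\begin{proof}
When $p=2$, the inequality in (ii) holds with a constant independent of $R$.
Interpolating with a large exponent, and taking adjoints, we see that (ii) alone implies
\begin{equation}\label{eq:vv}
\Bigl\|\Bigl(\sum_\lambda|\phi_\lambda(D)f_\lambda|^2\Bigr)^{1/2}\Bigr\|_p\lesssim R^{d|1/p-1/2|+\eps}\Bigl\|\Bigl(\sum_\lambda|f_\lambda|^2\Bigr)^{1/2}\Bigr\|_p\qquad(1<p<\infty).
\end{equation}

Subtracting a constant and normalising, we may suppose that $F(0)=0$ and $\|F\|_{(s)}\le1$.
Choose a real $\psi$ as in (iii) with no zeros in $\{1/2\le|\mu|\le2\}$.
Choose a smooth $\eta_0$ supported in that set such that $\sum_\lambda\eta_0(\mu/\lambda)=1$ when $|\mu|\ge1$.
The functions $G_\lambda=F(\lambda\,\cdot)\,\eta_0\,\psi^{-3}$ are uniformly bounded in $C^s$.
A dyadic decomposition of their Fourier transforms gives $G_\lambda=\sum_RG_{\lambda,R}$, where $G_{\lambda,R}\in\cE_R$ and $\|G_{\lambda,R}\|_\infty\lesssim R^{-s}$.
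The function $\phi_{\lambda,R}=R^s(G_{\lambda,R}\psi)(\cdot/\lambda)$ is $(\lambda,2R)$-admissible.

Put $F_1=F\sum_\lambda\eta_0(\cdot/\lambda)$. For bounded $f$ and $g$,
\[
\ip{F_1(D)f}{g}=\sum_RR^{-s}\sum_\lambda\ip{\phi_{\lambda,R}(D)\psi(D/\lambda)f}{\psi(D/\lambda)g}.
\]
By \eqref{eq:vv} and (iii), the inner sum is $O(R^{d|1/p-1/2|+\eps}\|f\|_p\|g\|_{p'})$.
So the series in $R$ converges when $\eps$ is small.
Finally, $(F-F_1)(D)$ is bounded on $L^p$ by (i).
\end{proof}

To estimate commutators in terms of $\|m\|_\infty$ we use a form of Bernstein's inequality for operators; compare \cite{AP}.

\begin{lemma}\label{lem:comm}
Suppose that $m\in\cE_T$, and that Duhamel's formula
\begin{equation}\label{eq:duhamel}
[A,e^{itD}]u=i\int_0^te^{i(t-\tau)D}v_\tau\,d\tau,\qquad v_\tau=[A,D]e^{i\tau D}u,
\end{equation}
holds for the operator $A$ and the vector $u$.
Then $\|[A,m(D)]u\|\lesssim T\|m\|_\infty\sup_{|\tau|\le T}\|v_\tau\|$.
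\end{lemma}

\begin{proof}
Integration against $\hat m$ gives $[A,m(D)]u=\int_{-T}^Tm_\tau(D)v_\tau\,d\tau$.
Here $m_\tau(\mu)$ is the integral of $i\,\hat m(t)e^{i(t-\tau)\mu}$ over $t>\tau$ if $\tau>0$, and minus its integral over $t<\tau$ if $\tau<0$.
Now
\[
\int m_\tau(\mu)e^{i\tau\mu'}\,d\tau=\frac{m(\mu')-m(\mu)}{\mu'-\mu},
\]
and by Bernstein's inequality the modulus of the right-hand side is at most $\|m\|_\infty\min(T,2/|\mu'-\mu|)$.
Plancherel's theorem gives $\int|m_\tau(\mu)|^2\,d\tau\lesssim T\|m\|_\infty^2$ for all $\mu$.
Hence $\int\|m_\tau(D)^*f\|^2\,d\tau\lesssim T\|m\|_\infty^2\|f\|^2$ for all $f$.
Pair $[A,m(D)]u$ with $f$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{The Cauchy--Riemann complex on the domain}

We normalise the euclidean inner product on forms so that $D^2$ acts on coefficients as $-\Delta$; other conventions multiply $\Box$ by a constant.
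Let $\delta$ be the distance to $\partial\Omega$.
Let $\rho$ be a smooth defining function that equals $-\delta$ in a collar $\Omega'=\{x\in\Omega:\delta(x)<c\}$, and let $\pi:\Omega'\to\partial\Omega$ be the nearest point projection.

The symbol of a first-order operator $P$ is defined by $\sigma_P(d\varphi)=[P,\varphi]$, and we write $\sigma=\sigma_D$.
Then $E=\sigma(\dbar\rho)$ is exterior multiplication by $\dbar\rho$, and $E^*=-\sigma(\partial\rho)$.
In the collar, $E^2=0$ and $EE^*+E^*E=1$, so $\Pi=E^*E$ is the orthogonal projection onto $\ker E^*$.
Define
\[
N=4\sum_j\rho_{\bar z_j}\partial_{z_j},\qquad L_j=\partial_{z_j}-\rho_{z_j}N .
\]
In the collar, $N\rho=1$ and $L_j\rho=0$. Moreover
\begin{equation}\label{eq:Dsplit}
D=E\bar N-E^*N+D_H,
\end{equation}
where $D_H$ is a combination of the $L_j$ and $\bar L_j$ with constant matrix coefficients.

Let $\cB$ be the space of forms $u\in H^1(\Omega)$ such that $E^*u=0$ on $\partial\Omega$; it is contained in $\Dom D$.
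Let $\cB^\infty$ be the subspace of those that are smooth on $\overline\Omega$.
The kernel of $D$ is the Bergman space, in degree $0$, and we denote its orthogonal complement by $\cH$.
We use two classical results (see \cite{FK}, \cite[Chapters 4 and 5]{ChS} or \cite[Chapters 2 and 3]{Str}).
The Morrey--Kohn--H\"ormander identity gives
\begin{equation}\label{eq:MKH}
\sum_j\|\partial_{\bar z_j}u\|\lesssim\|Du\|\qquad\forall u\in\cB^\infty .
\end{equation}
Kohn's regularity theorem says that, if $s\ge0$, $u\in\cH\cap\Dom D$ and $Du\in H^s$, then
\begin{equation}\label{eq:Kohn}
\|u\|_{H^{s+1/2}}\le C_s\|Du\|_{H^s}.
\end{equation}
In particular, Hypothesis (i) of Theorem \ref{thm:abstract} holds.

Let $\cS$ be the space of forms that are smooth on $\overline\Omega$ and lie in the domain of every power of $D$, and put $\cS_0=\cS\cap\cH$.
By \eqref{eq:Kohn}, smoothness is automatic for elements of $\cH$ in the domain of every power of $D$.
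Hence $\cS$ is invariant under $m(D)$ for bounded $m$, because $m(D)u-m(0)u\in\cS_0$.

If $\varphi$ is real and Lipschitz, then multiplication by $\varphi$ preserves $\Dom D$ and $|\sigma(d\varphi)|=|\nabla\varphi|$.
Gronwall's inequality then gives $\|e^\varphi e^{itD}f\|\le e^{|t|\|\nabla\varphi\|_\infty}\|e^\varphi f\|$, and so $D$ has finite propagation speed:
\begin{equation}\label{eq:fps}
\supp e^{itD}f\subseteq\{x:\operatorname{dist}(x,\supp f)\le|t|\}.
\end{equation}
Let $D_0$ be the corresponding operator on all of $\C^n$.
By uniqueness, $e^{itD}f=e^{itD_0}f$ when $\operatorname{dist}(\supp f,\partial\Omega)>|t|$.

A smooth complex vector field $V$ on $\overline\Omega$ is \emph{tangential} if $V\rho=0$ on $\partial\Omega$, and \emph{allowable} if both $\partial\rho$ and $\dbar\rho$ annihilate it on $\partial\Omega$.
Vector fields act on the coefficients of forms.
For tangential $V$, put $\nabla_V=V+(2\Pi-1)V(\Pi)$.
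In the collar this operator equals $\Pi V\Pi+(1-\Pi)V(1-\Pi)$, so it maps $\cB^\infty$ into itself.

\begin{lemma}\label{lem:good}
For all $u\in\cB^\infty$,
\begin{equation}\label{eq:normalH1}
\|E^*u\|_{H^1}\lesssim\|Du\|+\|u\| .
\end{equation}
Further, let $P$ be a first-order operator such that $\sigma_P(\partial\rho)$ vanishes on $\ker E^*$ at every boundary point; for example, $P$ may be an allowable field. Then
\begin{equation}\label{eq:good}
\|Pu\|\lesssim\|Du\|+\|u\|_{H^{1/2}} .
\end{equation}
\end{lemma}

\begin{proof}
For functions in $H^1_0$, the $L^2$ norms of the full gradient and of the antiholomorphic gradient are comparable.
So \eqref{eq:normalH1} follows from \eqref{eq:MKH}.

Next let $L$ be a tangential field of type $(1,0)$. Two integrations by parts give
\[
\|Lu\|^2\lesssim\|\bar Lu\|^2+|\ip{[L,\bar L]u}{u}|+\|u\|^2 .
\]
The field $[L,\bar L]$ is tangential, so it is bounded from $H^1$ to $L^2$ and from $L^2$ to $(H^1)^*$.
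By interpolation, the middle term is $O(\|u\|_{H^{1/2}}^2)$.
Thus \eqref{eq:good} holds for $L$.

In general, $P=MN+P'$, where $M=\sigma_P(\partial\rho)$ and $P'$ is a combination of the $L_j$, the $\partial_{\bar z_j}$ and the identity.
By hypothesis, $M-MEE^*$ vanishes on $\partial\Omega$.
Hence $(M-MEE^*)N$ is a matrix multiple of the tangential field $\rho N$.
Finally $MEE^*Nu=MEN(E^*u)+O(|u|)$, which is controlled by \eqref{eq:normalH1}.
\end{proof}

\begin{lemma}\label{lem:reeb}
There is a tangential field $Z$ such that, for all $u\in\cB^\infty$,
\[
\|[\nabla_Z,D]u\|\lesssim\|Du\|+\|u\|_{H^{1/2}}
\qquad\text{and}\qquad
\|u\|_{H^1}\lesssim\|\nabla_Zu\|+\|Du\|+\|u\| .
\]
\end{lemma}

\begin{proof}
Write $\theta=\partial\rho$.
We look for $Z$ in the form $(1+\kappa\rho)(N-\bar N)+X$, where $\kappa$ is a smooth function and $X$ is a combination of the $L_j$ and $\bar L_j$.
Then $\theta(Z)=1+\kappa\rho$ in the collar.
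At boundary points, Cartan's formula for the Lie derivative reads
\[
\mathfrak L_Z\theta=\kappa\,d\rho+\iota_{N-\bar N}\,d\theta+\iota_X\,d\theta .
\]
Since the Levi form is nondegenerate, we may choose $X$ so that this covector annihilates all the $L_j$ and $\bar L_j$.
It is then a combination of $\partial\rho$ and $\dbar\rho$, and we choose $\kappa$ so that it is a multiple of $\partial\rho$.

The operator $P=[\nabla_Z,D]$ is of first order, and
\[
\sigma_P(\xi)=[\nabla_Z,\sigma(\xi)]-\sigma(\mathfrak L_Z\xi)
\]
for every $1$-form $\xi$.
Indeed, for exact $\xi$ this is the Jacobi identity, and both sides are linear over smooth functions.
Take $\xi=\theta$.
On $\partial\Omega$, the second term is a multiple of $E^*$.
The first is $-[\nabla_Z,E^*]$, which vanishes on $\ker E^*$ at boundary points, because $Z$ is tangential and $\nabla_Z$ preserves $\cB^\infty$.
So Lemma \ref{lem:good} gives the first estimate.

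For any field $Y$, Lemma \ref{lem:good} also applies to $Y-\theta(Y)Z$.
The second estimate follows on absorbing $\|u\|_{H^{1/2}}$ by interpolation.
\end{proof}

We shall work with the negative norm
\[
\|g\|_*=\sup\{|\ip gu|:u\in\cB,\ \|u\|_{H^1}\le1\}.
\]

\begin{proposition}\label{prp:H1}
Suppose that $m\in\cE_T$, or that $m(\mu)=e^{it\mu}$ with $|t|\le T$.
Then $m(D)$ preserves $\cB$, and
\[
\|m(D)u\|_{H^1}\lesssim(1+T)\|m\|_\infty\|u\|_{H^1},\qquad
\|m(D)g\|_*\lesssim(1+T)\|m\|_\infty\|g\|_*
\]
for all $u\in\cB$ and $g\in L^2$.
\end{proposition}

\begin{proof}
Suppose first that $u\in\cS$.
Then \eqref{eq:duhamel} holds with $A=\nabla_Z$.
Since $e^{i\tau D}u-u\in\cH$, it follows from \eqref{eq:Kohn} that $\|e^{i\tau D}u\|_{H^{1/2}}\lesssim\|u\|_{H^1}$ for all $\tau$.
So $\|[\nabla_Z,D]e^{i\tau D}u\|\lesssim\|u\|_{H^1}$, by Lemma \ref{lem:reeb}.
Lemma \ref{lem:comm}, or \eqref{eq:duhamel} itself, now gives
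\[
\|\nabla_Zm(D)u\|\lesssim(1+T)\|m\|_\infty\|u\|_{H^1},
\]
and the first estimate follows from the second part of Lemma \ref{lem:reeb}.

It remains to see that $\cS$ is dense in $\cB$; the second estimate then follows by duality.
Clearly $\cB^\infty$ is dense in $\cB$.
Take $u\in\cB^\infty$.
Since $\sigma(d\rho)$ is invertible on $\partial\Omega$, Borel's lemma provides a smooth $\tilde u$ with the same boundary values as $u$ such that $D\tilde u$ vanishes to infinite order on $\partial\Omega$.
Then $\tilde u\in\cS$, and $u-\tilde u\in H^1_0$ is a limit of forms in $C_c^\infty(\Omega)$, which also lie in $\cS$.
\end{proof}

\section{Analysis of forms near the boundary}

For $\lambda\ge1$, put
\[
\|u\|_{[\lambda]}=\sum_{j=0}^M\lambda^{-j}\|D^ju\| .
\]
The integer $M$ is independent of $\lambda$ and $u$, and may increase from one estimate to the next.
If $\phi$ is $(\lambda,R)$-admissible, then
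\begin{equation}\label{eq:adm}
\phi(D)f\in\cS_0\qquad\text{and}\qquad\|\phi(D)f\|_{[\lambda]}\lesssim\|f\|\qquad\forall f\in L^2 .
\end{equation}

We say that an operator has \emph{type $(k,l)$} if it is a sum of terms, each of which is a smooth matrix times a product of at most $k$ allowable fields and at most $l$ further vector fields.

\begin{lemma}\label{lem:bern}
If $P$ has type $(k,l)$, then $\|Pu\|\lesssim\lambda^{k+2l}\|u\|_{[\lambda]}$ for all $u\in\cS_0$ and $\lambda\ge1$.
\end{lemma}

\begin{proof}
We use induction on $(k,l)$ in the lexicographic order.
The case where $k=0$ follows from \eqref{eq:Kohn}, so let $k\ge1$.

Interchanging two factors, moving a matrix to the left, or replacing a tangential field $V$ by $\nabla_V$ produces errors of types $(k-2,l+1)$, $(k-1,l)$ and $(k,l-1)$.
These are covered by the inductive hypothesis.
Every vector field is a combination, with matrix coefficients, of $D$ and tangential fields.
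So a factor that is not tangential may be moved to the right end and replaced by tangential fields, at the cost of a term $P'Du$ with $P'$ of type $(k,l-1)$.
As $Du\in\cS_0$, this term is also covered.

We may therefore suppose that $P=XW$, where $X$ is allowable and $W$ is a product of operators $\nabla_V$, of type $(k-1,l)$.
Then $Wu\in\cB^\infty$, and \eqref{eq:good} gives
\[
\|XWu\|\lesssim\|WDu\|+\|[D,W]u\|+\|Wu\|^{1/2}\|Wu\|_{H^1}^{1/2}.
\]
Each $[D,\nabla_V]$ is of first order, so $[D,W]$ is a sum of operators of types $(k-2,l+1)$ and $(k-1,l)$.
The first derivatives of $Wu$ come from operators of type $(k-1,l+1)$.
By the inductive hypothesis, each of the three terms is $O(\lambda^{k+2l}\|u\|_{[\lambda]})$.
\end{proof}

We now fix some notation.
Let $c_0$ be a small constant depending on $\Omega$.
Suppose that $\lambda\ge1/c_0$, and that $y\in\Omega$ satisfies $\delta(y)\le1/\lambda$.
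Choose unitary coordinates $(z,w)\in\C^{n-1}\times\C$ centred at $y$, such that the positive $\Re w$ axis is the inner normal direction.
Then
\begin{equation}\label{eq:taylor}
-\rho(z,w)=\delta(y)+\Re w+O(|z|^2+|w|^2).
\end{equation}
Put
\[
a=\max(\delta(y),\lambda^{-2}),
\]
and, when $a\le b\le c_0$,
\[
S_b=\{w:|\Im w|<\Re w<b\},\qquad
\Gamma_b=\{(z,w):|z|<c_0/\lambda,\ w-|z|/\lambda\in S_b\}.
\]
On $\Gamma_b$ we have $|z|^2\le c_0\Re w$ and $|w|\le\sqrt2\,\Re w\le3b$.
So $\Gamma_b\subseteq\Omega$, by \eqref{eq:taylor}, if $c_0$ is small.
All the constants below are uniform in $y$.

\begin{proposition}\label{prp:point}
Suppose that $u\in\cS_0$ and $0<\eps<1$.
If $\delta(y)\ge1/\lambda$, then $|u(y)|\lesssim\lambda^n\|u\|_{[\lambda]}$.
If $\delta(y)\le1/\lambda\le c_0$, then
\[
|u(y)|\lesssim\lambda^{n-1}a^{-1}\|u\|_{L^2(\Gamma_a)}^{1-\eps}\|u\|_{[\lambda]}^{\eps}.
\]
\end{proposition}

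\begin{proof}
The first assertion is the interior estimate for the Laplacian on the ball $B(y,1/\lambda)$.

For the second, put $v(z,w)=u(z/\lambda,aw)$.
The map $(z,w)\mapsto(z/\lambda,aw)$ takes the fixed convex set $Q=\{|z|<c_0,\ |\Im w|+|z|<\Re w<1\}$ into $\Gamma_a$, and $0\in\overline Q$.
When $k>n/\eps$, Sobolev's inequality and interpolation give
\[
|v(0)|\lesssim\|v\|_{L^2(Q)}^{1-\eps}\|v\|_{H^k(Q)}^\eps .
\]
So it is enough to show that $\|v\|_{H^k(Q)}\lesssim\lambda^{n-1}a^{-1}\|u\|_{[\lambda]}$ for all $k$.

In the present coordinates, $\rho_{z_j}(y)=0$ when $j<n$, and
\[
\lambda^{-1}\partial_{z_j}=\lambda^{-1}L_j+(\lambda\rho_{z_j})\,\lambda^{-2}N .
\]
On $B(y,10/\lambda)$, the coefficient $\lambda\rho_{z_j}$ is bounded, and it stays bounded under repeated application of the fields $\lambda^{-1}\partial$.
By Lemma \ref{lem:bern}, any product of the operators $\lambda^{-1}\partial_{z_j}$, $\lambda^{-2}\partial_w$ and their conjugates, applied to $u$, has norm $O(\|u\|_{[\lambda]})$ in $L^2(\Omega\cap B(y,10/\lambda))$.
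This is the required estimate if $a=\lambda^{-2}$.

If $a=\delta(y)>\lambda^{-2}$, then by \eqref{eq:taylor} the form $v$ is defined on a fixed neighbourhood $Q'$ of $\overline Q$.
The Laplacian of $v$ corresponds to the operator
\[
\lambda^{-2}\Delta_z+a^2\Delta_w=(1-\lambda^2a^2)\,\lambda^{-2}\Delta_z-\lambda^2a^2\,\lambda^{-2}D^2,
\]
and $\lambda a\le1$.
Applying what we have just proved to the forms $\lambda^{-2j}D^{2j}u$, we see that $\|\Delta^jv\|_{L^2(Q')}\lesssim\lambda^{n-1}a^{-1}\|u\|_{[\lambda]}$ for all $j$.
Interior elliptic regularity completes the proof.
\end{proof}

The next lemma exploits the fact that $\Gamma_a$ is thin in two real directions.

\begin{lemma}\label{lem:split}
Suppose that $g\in L^2$ vanishes outside $\Gamma_a$ and that $a\le b\le c_0$.
Then $g=g'+g''$, where $g'$ and $g''$ vanish outside $\Gamma_b$, and
\[
\|g''\|\le\frac ab\|g\|,\qquad\|g'\|\le2\|g\|,\qquad\|wg'\|\lesssim a\|g\|,\qquad\|g'\|_*\lesssim a\log\frac{2b}a\,\|g\| .
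\]
\end{lemma}

\begin{proof}
For each $z$, the slice of $\Gamma_b$ is a translate of $S_b$, which has area $b^2$.
Let $g''(z,\cdot)$ be constant on this slice, with the same integral as $g(z,\cdot)$.
The first three estimates are immediate.

Write $u_t$ for the mean over $S_t$ of a function $u$ of $w$.
Poincar\'e's inequality gives $|u_t-u_{t'}|\lesssim\|\nabla u\|_{L^2(S_b)}$ when $t\le t'\le\min(2t,b)$.
Hence
\[
\|u-u_b\|_{L^2(S_a)}\le\|u-u_a\|_{L^2(S_a)}+a\,|u_a-u_b|\lesssim a\log(2b/a)\,\|\nabla u\|_{L^2(S_b)}.
\]
On each slice, the pairing of $g'$ with $u$ equals that of $g$ with $u-u_b$.
Integration in $z$ gives the last estimate.
\end{proof}

We also need a version of \eqref{eq:normalH1} with one derivative less.

\begin{lemma}\label{lem:normal}
For all $v\in\Dom D$ and $\lambda\ge1$,
\[
\|E^*v\|\lesssim\|Dv\|_*+\lambda\|v\|_*+\lambda^{-1}\|v\| .
\]
\end{lemma}

\begin{proof}
Given $f\in L^2$, solve the Dirichlet problem $(\lambda^2-\Delta)h=f$ with $h\in H^2\cap H^1_0$.
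Then $\|h\|_{H^2}+\lambda\|h\|_{H^1}\lesssim\|f\|$.
On $\partial\Omega$, with $\partial_\nu$ the outer normal derivative,
\[
D(Eh)=(E-E^*)E\,\partial_\nu h=-E^*E\,\partial_\nu h\in\ker E^* .
\]
So both $Eh$ and $D(Eh)$ lie in $\cB$.
Since $Ef=(\lambda^2+D^2)Eh+[\Delta,E]h$,
\[
\ip{E^*v}{f}=\lambda^2\ip{v}{Eh}+\ip{Dv}{D(Eh)}+\ip{v}{[\Delta,E]h}.
\]
The three terms are bounded by multiples of $\lambda\|v\|_*\|f\|$, $\|Dv\|_*\|f\|$ and $\lambda^{-1}\|v\|\|f\|$.
\end{proof}

\section{Plancherel type weighted $L^2$ estimates}

In this section $\phi$ is $(\lambda,R)$-admissible, and we write
\[
U=\phi(D),\qquad T=R/\lambda .
\]
By \eqref{eq:fps}, the value $Uf(y)$ depends only on the restriction of $f$ to $B(y,2T)$.

\begin{proposition}\label{prp:planch}
Suppose that $g\in L^2$.
\begin{enumerate}[(i)]
\item If $0<t\le1/\lambda$, then $\|\one_{\{\delta\ge t\}}U^*g\|\lesssim(1+T)\,t^{-1}\|g\|_*$.
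\item If $T\le1$, $\delta(y)\le1/\lambda\le c_0$ and $\supp g\subseteq B(y,10T)$, then
\[
\|w\,U^*g\|\lesssim\|wg\|+R\|g\|_*+T^2\|g\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Choose $\chi\in\cE_{1/2}$ with $\chi(0)=1$, and put $\chi_1(\mu)=(1-\chi(\mu))/\mu$.
Then $\hat\chi_1$ is bounded and supported in $[-1/2,1/2]$.
If $f$ is supported in $\{\delta\ge t\}$, then
\[
f=f_1+tDf_2,\qquad\text{where}\quad f_1=\chi(tD_0)f,\quad f_2=\chi_1(tD_0)f .
\]
Both $f_1$ and $f_2$ are supported in $\{\delta\ge t/2\}$, and their $H^1$ norms are $O(t^{-1}\|f\|)$.
Apply Proposition \ref{prp:H1} to $\phi(\mu)$ and to $t\mu\,\phi(\mu)$, which are uniformly bounded elements of $\cE_T$.
This gives $Uf\in\cB$ and $\|Uf\|_{H^1}\lesssim(1+T)t^{-1}\|f\|$, and (i) follows by duality.

(ii) Let
\[
J=(\lambda^{-1}D-i)^{-1}=i\lambda\int_0^\infty e^{-\lambda t}e^{-itD}\,dt,
\]
and put $v_\tau=e^{i\tau D}Jg$ for $|\tau|\le T$.
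Note that $DJ=\lambda(1+iJ)$.
By Proposition \ref{prp:H1},
\[
\lambda\|v_\tau\|_*+\|Dv_\tau\|_*\lesssim\lambda\|g\|_* ,
\]
so Lemma \ref{lem:normal} gives $\|E^*v_\tau\|\lesssim\lambda\|g\|_*+\lambda^{-1}\|g\|$.
Also $\|\,|\cdot-y|\,v_\tau\|\lesssim T\|g\|$, by \eqref{eq:fps} and the integral formula for $J$.

Since $dw=-2\,\partial\rho(y)$, the commutator $[D,w]$ is the constant matrix $2E^*(y)$.
At a point $x$, this differs from $2E^*(x)$ by $O(|x-y|)$.
As $\lambda^{-1}\le T$, we conclude that
\[
\|[D,w]v_\tau\|\lesssim\lambda\|g\|_*+T\|g\|\qquad(|\tau|\le T).
\]
Now $U^*=\phi_1(D)J$, where $\phi_1(\mu)=(\mu/\lambda-i)\overline{\phi(\mu)}$ is a uniformly bounded element of $\cE_T$.
Moreover $[w,J]=\lambda^{-1}J[D,w]J$. Hence
\[
wU^*g=[w,\phi_1(D)]Jg+\lambda^{-1}\phi_1(D)J[D,w]v_0+U^*(wg).
\]
Lemma \ref{lem:comm} applies to the first term, because $[D,w]$ is bounded.
So the first two terms have norm $O(T\lambda\|g\|_*+T^2\|g\|)$, as required.
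\end{proof}

\begin{corollary}\label{cor:kernel}
Suppose that $\delta(y)\le1/\lambda\le c_0$ and $0<\eps<1$. Then
\[
|Uf(y)|\lesssim\kappa\,\lambda^{n-1}a^{-1}\|f\|
\]
in each of the following cases:
\begin{enumerate}[(a)]
\item $\kappa=1$, and $f$ is arbitrary;
\item $\kappa=(1+T)(a/t)^{1-\eps}$, where $a\le t\le1/\lambda$, and $f$ is supported in $\{\delta\ge t\}$;
\item $\kappa=R^2(a/b)^{1-\eps}$, where $a\le b\le2T\le c_0$, and $f$ is supported in $\{|w|\ge b\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (a) follows from Proposition \ref{prp:point} and \eqref{eq:adm}.

Let $g$ be a unit vector that vanishes outside $\Gamma_a$.
Split it by Lemma \ref{lem:split}, at scale $t$ in case (b) and at scale $b$ in case (c).
Estimate $U^*g''$ in $L^2$, and $U^*g'$ by Proposition \ref{prp:planch}.
Since $T^2\le R^2a$, this gives
\[
\|\one_{\{\delta\ge t\}}U^*g\|\lesssim(1+T)\frac at\log\frac{2t}a
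\qquad\text{and}\qquad
\|\one_{\{|w|\ge b\}}U^*g\|\lesssim R^2\frac ab\log\frac{2b}a .
\]
By duality, the same quantities bound $\|Uf\|_{L^2(\Gamma_a)}/\|f\|$ in cases (b) and (c).
Now apply Proposition \ref{prp:point}, with $\eps/2$ in place of $\eps$, and \eqref{eq:adm}.
\end{proof}

These estimates lead to averages over a two-parameter family of sets.
For $\zeta\in\partial\Omega$, put
\[
\beta(\zeta,T,b)=\Bigl\{\zeta'\in\partial\Omega:|\zeta'-\zeta|\le T,\ \Bigl|\sum_j\rho_{z_j}(\zeta)(\zeta_j'-\zeta_j)\Bigr|\le b\Bigr\}.
\]

\begin{lemma}\label{lem:flag}
Fix $C\ge1$. The operator
\[
\cM\omega(\zeta)=\sup_{T^2\le b\le T\le1}\frac1{T^{2n-2}b}\int_{\beta(\zeta,CT,Cb)}|\omega|
\]
is bounded on $L^r(\partial\Omega)$ when $1<r<\infty$.
\end{lemma}

\begin{proof}
Let $M_1$ be the Hardy--Littlewood maximal operator on $\partial\Omega$, and $M_2$ the maximal operator for the nonisotropic balls $\beta(\zeta,T,T^2)$.
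Both are bounded on $L^r$; for $M_2$, see \cite{S2}.
Values of $T$ that are bounded below contribute at most a multiple of $\|\omega\|_1$, so suppose that $T$ is small.

Parametrise $\partial\Omega$ near $\zeta$ by $(z,\Im w)$, in coordinates adapted to $\zeta$.
Then $\beta(\zeta,CT,Cb)$ lies in $Q_1=\{|z|\le CT,\ |\Im w|\le2Cb\}$.
The set $Q_2=\{|z|\le2CT,\ |\Im w|\le T^2\}$ lies in a nonisotropic ball with centre $\zeta$ and radius $O(T)$.
For each point of $Q_1$, the points of $Q_2$ within distance $C'b$ of it form a set of measure at least a multiple of $b^{2n-2}T^2$.
By Fubini's theorem,
\[
b^{2n-2}T^2\int_{Q_1}|\omega|\lesssim b^{2n-1}\int_{Q_2}M_1\omega\lesssim b^{2n-1}T^{2n}M_2M_1\omega(\zeta).\qedhere
\]
\end{proof}

\begin{proposition}\label{prp:vv}
Hypothesis (ii) of Theorem \ref{thm:abstract} holds with $d=2n$.
\end{proposition}

\begin{proof}
Fix $p>2$, let $r$ be the exponent conjugate to $p/2$, and take $\eps<\min(1/6,2/(3p))$.
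We shall prove the estimate with the factor $R^{n+2\eps}$.

\emph{Step 1: long times.}
Suppose that $2T>c_0$, so that $\lambda\lesssim R$. We claim that
\begin{equation}\label{eq:long}
\|U\|_{L^\infty\to L^\infty}\lesssim T\lambda^{n+\eps}\lesssim R^{n+\eps}.
\end{equation}
If $\lambda<1/c_0$, this follows from \eqref{eq:Kohn} and \eqref{eq:adm}.
Otherwise let $|f|\le1$.
If $\delta(y)\ge1/\lambda$, then $|Uf(y)|\lesssim\lambda^n$ by Proposition \ref{prp:point}.

If $\delta(y)<1/\lambda$, we cut $f$ into pieces supported in $\{\delta\le a\}$, in the layers $\{2^{j-1}a<\delta\le\min(2^ja,1/\lambda)\}$ for $j\ge1$, and in $\{\delta>1/\lambda\}$.
Since $\lambda^2a\ge1$, Corollary \ref{cor:kernel} shows that these pieces contribute at most multiples of
\[
\lambda^n,\qquad T\lambda^n2^{-j(1/2-\eps)},\qquad T\lambda^n(\lambda a)^{-\eps}\le T\lambda^{n+\eps}
\]
respectively. This proves \eqref{eq:long}.

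The same bound holds on $L^p$ by interpolation.
Only $O(\log2R)$ dyadic values of $\lambda$ satisfy $2R/\lambda>c_0$, so their contribution is controlled by the triangle inequality.

\emph{Step 2: a pointwise estimate for short times.}
Suppose from now on that $2T\le c_0$.
Fix $y$ with $\delta(y)\le1/\lambda$.
For a point $x$ of $\Omega\cap B(y,2T)$, write $t=\delta(x)$ and $t'=\delta(y)$, and define
\[
\cK(t,t')=\frac1{t+t'}\Bigl(\frac{t+t'}{t'}\Bigr)^{3\eps},\qquad
b_k=\min\{2^kR^2(t+t'+\lambda^{-2}),\,T\}\quad(k\ge0).
\]
Note that $T^2\le b_k\le T$.

We partition $\Omega\cap B(y,2T)$ as follows.
Let $\Omega_\infty$ be the part where $t>1/\lambda$.
A point $x$ with $t\le1/\lambda$ belongs to $\Omega_{jk}$ if $j$ is the least nonnegative integer such that $t\le2^ja$, and $k$ is then the least nonnegative integer such that $|w|\le2^{j+k}R^2a$.
We apply Corollary \ref{cor:kernel} to $f\one_{\Omega_{jk}}$, using case (a) if $j=k=0$, case (b) if $j>k=0$, and case (c) if $k>0$.
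In all cases,
\[
|U(f\one_{\Omega_{jk}})(y)|\lesssim R^{2\eps}2^{-(j+k)(1-\eps)}\lambda^{n-1}a^{-1}\|f\|_{L^2(\Omega_{jk})}.
\]
We treat $\Omega_\infty$ by case (b), and apply the Cauchy--Schwarz inequality with the weights $2^{\eps(j+k)}$. This gives
\[
|Uf(y)|^2\lesssim\lambda^{2n}(\lambda a)^{-2\eps}\int_{\Omega_\infty}|f|^2
+\sum_{j,k}R^{2n+4\eps}\,2^{-k(1-3\eps)}\,\frac{2^{3\eps j}}{2^ja}\,\frac1{T^{2n-2}\,2^{j+k}R^2a}\int_{\Omega_{jk}}|f|^2 .
\]

On $\Omega_{jk}$ we have $2^ja\simeq t+t'+\lambda^{-2}$ and $2^j\lesssim(t+t')/t'$.
Hence
\[
2^{3\eps j}/(2^ja)\lesssim\cK(t,t'),\qquad |w|+t+t'\lesssim b_k\lesssim2^{j+k}R^2a .
\]
On $\Omega_\infty$ we have $b_0=T$, $|w|+t+t'\lesssim T$ and $(\lambda a)^{-1}\le t/t'$, so that $T^{-1}(\lambda a)^{-2\eps}\lesssim\cK(t,t')$.
Finally, the conditions $|x-y|\le2T$ and $|w|+t+t'\lesssim b_k$ imply that $\pi y\in\beta(\pi x,CT,Cb_k)$, because $T^2\le b_k$.
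Altogether,
\begin{equation}\label{eq:pointwise}
|Uf(y)|^2\lesssim R^{2n+4\eps}\sum_{k\ge0}2^{-k/2}\int_{\Omega'}\cK(t,t')\,\frac{\one_{\beta(\pi x,CT,Cb_k)}(\pi y)}{T^{2n-2}b_k}\,|f(x)|^2\,dx .
\end{equation}

\emph{Step 3: a weighted inequality.}
Let $\omega\ge0$ be a function on $\Omega$.
Identify the collar with $\partial\Omega\times(0,c)$ by means of $(\pi,\delta)$, and put
\[
\widetilde\omega(\zeta,t)=\int_0^c\cK(t,t')\,\cM[\omega(\cdot,t')](\zeta)\,dt'
\]
in the collar and $\widetilde\omega=0$ elsewhere.
The kernel $\cK$ is homogeneous of degree $-1$, and $\int_0^\infty\cK(1,t')\,t'^{-1/r}\,dt'<\infty$, since $3\eps<2/p=1-1/r$.
By Minkowski's inequality and Lemma \ref{lem:flag}, $\|\widetilde\omega\|_r\lesssim\|\omega\|_r$.

Integrate \eqref{eq:pointwise} against $\omega(y)$, first in $\pi y$; note that $b_k$ depends on $y$ only through $t'$.
At points where $\delta(y)>1/\lambda$, use instead the bound
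\[
|Uf(y)|^2\lesssim R^{2n}T^{-2n}\int_{\Omega\cap B(y,2T)}|f|^2
\]
from Proposition \ref{prp:point}.
With $M_0$ the Hardy--Littlewood maximal operator on $\C^n$, we obtain
\[
\int_\Omega|Uf|^2\,\omega\lesssim R^{2n+4\eps}\int_\Omega|f|^2\,(\widetilde\omega+M_0\omega).
\]
The weight on the right does not depend on $\lambda$.
Apply this to each $\phi_\lambda(D)f_\lambda$, sum over $\lambda$, and take the supremum over all $\omega$ with $\|\omega\|_r\le1$.
\end{proof}

\section{Square function estimates}

\begin{proposition}\label{prp:LP}
Hypothesis (iii) of Theorem \ref{thm:abstract} holds.
\end{proposition}

\begin{proof}
Write $\psi_\lambda=\psi(D/\lambda)$.
By Proposition \ref{prp:vv}, the inequality \eqref{eq:vv} holds for these operators, with $R=1$, whenever $1<p<\infty$.
In particular, we may discard finitely many $\lambda$, and suppose that $\{\delta\le2/\lambda\}$ lies in the collar.

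\emph{Step 1: reduction to the boundary layer.}
On $\{\delta>1/\lambda\}$ we have $\psi_\lambda f=\psi(D_0/\lambda)f$, where $f$ is extended by zero.
The operator $\psi(D_0)$ is convolution with a matrix of Schwartz functions of mean zero, so this part is controlled by the classical Littlewood--Paley inequality.

For $j\ge0$, let $I_{\lambda,j}$ denote multiplication by the indicator function of $\{\delta\le2^{1-j}/\lambda\}$.
On $\{\delta\le1/\lambda\}$ we have $\psi_\lambda f=\psi_\lambda I_{\lambda,0}f$, by \eqref{eq:fps}.
It is therefore enough to prove that the map $f\mapsto(\psi_\lambda I_{\lambda,0}f)_\lambda$ is bounded from $L^p(\Omega')$ to $L^p(\Omega;\ell^2)$.

\emph{Step 2: a horizontal decomposition.}
Let $\cL$ be the self-adjoint operator on $L^2(\Omega')$ associated with the closure of the quadratic form
\[
\|g\|^2+\sum_j\bigl(\|L_jg\|^2+\|\bar L_jg\|^2\bigr)
\]
on $C^\infty(\overline{\Omega'})$; it acts on the coefficients of forms.
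The operator $\cL-1$ acts as a sub-Laplacian on each level set of $\delta$.
So it generates a symmetric Markov semigroup, and it commutes with functions of $\delta$.
For $\mu\in2^{\mathbb Z}$, put
\[
A_\mu=e^{-\cL/\mu^2},\qquad B_\mu=A_{2\mu}-A_\mu=\cL\int_{1/(4\mu^2)}^{1/\mu^2}e^{-t\cL}\,dt .
\]
By Stein's theorem on multipliers of Laplace transform type \cite[Chapter IV]{S1}, the sums $\sum_\mu\pm B_\mu$ are uniformly bounded on $L^p$. Hence
\begin{equation}\label{eq:horLP}
\Bigl\|\Bigl(\sum_\mu|B_\mu f|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\|f\|_p\qquad(1<p<\infty).
\end{equation}
Telescoping sums show that $I_{\lambda,0}=\sum_{j\ge0}(V^1_{\lambda,j}+V^2_{\lambda,j}+V^3_{\lambda,j})$, strongly on $L^2(\Omega')$, where
\[
V^1_{\lambda,j}=I_{\lambda,0}B_{2^j\lambda},\qquad
V^2_{\lambda,j}=I_{\lambda,j+1}B_{2^{-j-1}\lambda},\qquad
V^3_{\lambda,j}=A_{2^{-j}\lambda}(I_{\lambda,j}-I_{\lambda,j+1}).
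\]
Put $\mathcal T^i_jf=(\psi_\lambda V^i_{\lambda,j}f)_\lambda$.
These maps are bounded from $L^p$ to $L^p(\ell^2)$, uniformly in $j$, for every $p\in(1,\infty)$.
When $i=1$ or $2$, this follows from \eqref{eq:vv} and \eqref{eq:horLP}.
When $i=3$, it follows from \eqref{eq:vv}, since for fixed $j$ the layers defined by $I_{\lambda,j}-I_{\lambda,j+1}$ are disjoint and $A_\mu$ is a contraction on $L^p$ of each of them.
By interpolation, it now suffices to show that
\begin{equation}\label{eq:decay}
\|\mathcal T^i_jf\|_{L^2(\ell^2)}\lesssim2^{-j/2}\|f\| .
\end{equation}

\emph{Step 3: two $L^2$ estimates.}
By \eqref{eq:good} and \eqref{eq:Kohn}, $\|\cL^{1/2}(\psi_\lambda^*f|_{\Omega'})\|\lesssim\lambda\|f\|$. Dually,
\begin{equation}\label{eq:high}
\|\psi_\lambda g\|\lesssim\lambda\|\cL^{-1/2}g\|\qquad\forall g\in L^2(\Omega').
\end{equation}
We claim also that
\begin{equation}\label{eq:low}
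\|\psi_\lambda g\|\lesssim\lambda^{-1}\|\cL^{1/2}g\|+2^{-j/2}\|g\|\qquad\text{if } g\in\Dom\cL^{1/2}\text{ and }g=I_{\lambda,j}g .
\end{equation}
To see this, write $\psi(\mu)=\mu\psi_1(\mu)$, take a unit vector $f$, and put $v=\psi_1(D/\lambda)^*f$.
Then $v\in\cS_0$ and $\ip{\psi_\lambda g}{f}=\lambda^{-1}\ip g{Dv}$.
In the collar, \eqref{eq:Dsplit} and the identity $1=EE^*+E^*E$ give
\[
Dv=E(E^*Dv)-N(E^*v)+E^*ED_Hv+O(|v|).
\]
After an integration by parts along the level sets of $\delta$, the last two terms contribute $O(\|\cL^{1/2}g\|)$ to $\ip g{Dv}$.

Let $h$ denote either $E^*Dv$ or $N(E^*v)$.
Then $\|h\|\lesssim\lambda$ and $\|h\|_{H^1}\lesssim\lambda^2$.
This follows from \eqref{eq:normalH1}, together with the estimate
\[
\|E^*v\|_{H^2}\lesssim\|\Delta(E^*v)\|\lesssim\|D^2v\|+\|v\|_{H^1}\lesssim\lambda^2,
\]
which holds by regularity for the Dirichlet problem and \eqref{eq:Kohn}.
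The trace inequality on the level sets of $\delta$ now gives
\[
\|I_{\lambda,j}h\|^2\lesssim2^{-j}\lambda^{-1}\|h\|\,\|h\|_{H^1}\lesssim2^{-j}\lambda^2,
\]
and \eqref{eq:low} follows.

By the spectral theorem,
\[
\sum_\mu\bigl(\mu^2\|\cL^{-1/2}B_\mu f\|^2+\|B_\mu f\|^2+\mu^{-2}\|\cL^{1/2}B_\mu f\|^2\bigr)\lesssim\|f\|^2,
\qquad\|\cL^{1/2}A_\mu\|\le\mu .
\]
So \eqref{eq:decay} follows from \eqref{eq:high} when $i=1$, from \eqref{eq:low} when $i=2$, and from \eqref{eq:low} and the disjointness of the layers when $i=3$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses of Theorem \ref{thm:abstract} hold with $d=2n$, by \eqref{eq:Kohn} and Propositions \ref{prp:vv} and \ref{prp:LP}.
This gives the estimate for $F(D)$.
Moreover $F(\Box)=G(D)$, where $G(\mu)=F(\mu^2)$, and $\|G\|_{(s)}\lesssim\|F\|_{(s)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
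The function $(1-|\mu|)_+^\alpha$ satisfies \eqref{eq:cond} for every $s<\alpha$, and the norm in \eqref{eq:cond} is invariant under dilations; this gives (i).
Part (ii) follows from Cauchy's estimates.
For (iii), apply Theorem \ref{thm:main} to $\sgn(D)$, which interchanges $Du$ and $\Box^{1/2}u$, and note that $\dbar u$ and $\dbar^*u$ have different degrees.
\end{proof}

\section{Some transplantation}

We prove Theorem \ref{thm:sharp} by blowing up the domain, in the manner of \cite{KST}.
Move a point of $\overline\Omega$ to the origin, and let $D_t$ be the operator associated with the domain $t\Omega$.
It is conjugate, by a dilation, to $D/t$.
If the origin is an interior point, put $G=\C^n$.
If it is a boundary point, choose adapted coordinates and put $G=\{(z,w):\Re w>0\}$.
Let $D_G$ be the operator $\dbar+\dbar^*$ on $G$.
We extend all these operators by zero, so that they act on $L^2(\C^n)$.

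\begin{lemma}\label{lem:transplant}
Suppose that $F$ is bounded, and continuous on $\R\setminus\{0\}$, and that $f\in L^2(G)$ is orthogonal to $\ker D_G$.
Then $F(D_t)f\to F(D_G)f$ in $L^2(\C^n)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
It is enough to show that $D_t\to D_G$ in the strong resolvent sense.
The forms $u\in C_c^\infty(\overline G)$ that satisfy the boundary condition are a core for $D_G$ on $L^2(G)$, by the density lemma \cite[Chapter 4]{ChS}.
Fix such a form.
In the interior case, $u\in\Dom D_t$ and $D_tu=D_Gu$ for large $t$.

In the boundary case, there are local diffeomorphisms $\Psi_t$ that take $t\Omega$ to $G$ and converge to the identity in $C^\infty$ on compact sets.
The projections $\Pi_t$ associated with $t\Omega$ converge in the same sense to the constant projection $\Pi_G$.
Define
\[
u_t=\Pi_t\bigl((\Pi_Gu)\circ\Psi_t\bigr)+\bigl((1-\Pi_G)u\bigr)\circ\Psi_t
\]
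on $t\Omega$.
Then $u_t\in\Dom D_t$, $u_t\to u$ and $D_tu_t\to D_Gu$ in $L^2(\C^n)$.

So in both cases the resolvents converge on a dense subspace of $L^2(G)$.
They also converge on $L^2(\C^n\setminus G)$, since $\one_{t\Omega}\to\one_G$ almost everywhere.
\end{proof}

By Fatou's lemma, an estimate of strong or weak type that holds for $F(D/t)$ on $(0,q)$-forms, uniformly in large $t$, passes to $F(D_G)$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) By duality we may suppose that $p<2$.
If the estimate holds, then blowing up at an interior point shows that it holds for $-\Delta$ on $\R^{2n}$.
Take $F(\mu)=\eta(\mu)e^{iR\mu}$, so that $\|F\|_{(s)}\lesssim R^s$.
Let $k=F(-\Delta)f$, where $f$ is a Schwartz function whose Fourier transform is $1$ on $\{|\xi|\le2\}$.
Then $\|k\|_2\simeq1$, and $\|k\|_\infty\lesssim R^{-n}$ by the dispersive estimate for the Schr\"odinger equation.
Since $\|k\|_2^2\le\|k\|_p^p\|k\|_\infty^{2-p}$, it follows that $\|k\|_p\gtrsim R^{2n(1/p-1/2)}$.
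Hence $s\ge2n(1/p-1/2)$.

For the other two parts we blow up at a boundary point.
On forms $f(z,w)\,d\bar z_1\wedge\dots\wedge d\bar z_q$, the operator $D_G^2$ acts as
\[
-\Delta_z+\Box_w,
\]
where $\Box_w=4(\partial_{\bar w})^*\partial_{\bar w}$ on the right half plane.
This operator has trivial kernel, because $-\Delta_z$ does.
The orthogonal projection $\mathbb P$ onto $\ker\Box_w$ is the Bergman projection of the half plane, whose kernel is a multiple of $(w+\bar w')^{-2}$.
Take test functions $f_1(z)$ and $f_2(w)$, smooth, compactly supported and nonnegative, with nonzero integrals.
Then $|\mathbb Pf_2(w)|\simeq|w|^{-2}$ for large $w$, so $\mathbb Pf_2\notin L^1$.

(ii) If the operators $e^{-t\Box_q}$ were uniformly bounded on $L^1$ for $0<t<1$, then
\[
\|f_1\|_1\|e^{-t\Box_w}f_2\|_1=\|e^{t\Delta_z}f_1\otimes e^{-t\Box_w}f_2\|_1
\]
would be bounded for all $t>0$.
Letting $t\to\infty$ would give $\mathbb Pf_2\in L^1$, a contradiction.

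(iii) Suppose that $\Box_q^{i\gamma}$ is of weak type $(1,1)$.
Rescaling multiplies this operator by a number of modulus one, so $(-\Delta_z+\Box_w)^{i\gamma}$ is also of weak type $(1,1)$.
Dilating $w$ alone, we see that the same holds for $(-\Delta_z+\kappa\Box_w)^{i\gamma}$, uniformly in $\kappa>0$.
By the spectral theorem,
\[
(-\Delta_z+\kappa\Box_w)^{i\gamma}-(-\Delta_z)^{i\gamma}\otimes\mathbb P-\kappa^{i\gamma}\,1\otimes\Box_w^{i\gamma}(1-\mathbb P)\longrightarrow0
\]
strongly on $L^2$ as $\kappa\to\infty$.
Let $\kappa\to\infty$ along two sequences on which $\kappa^{i\gamma}=1$ and $\kappa^{i\gamma}=-1$, and add the limits.
It follows that $(-\Delta_z)^{i\gamma}\otimes\mathbb P$ is of weak type $(1,1)$.

However,
\[
|(-\Delta_z)^{i\gamma}f_1(z)|\,|\mathbb Pf_2(w)|\simeq|z|^{-(2n-2)}|w|^{-2}
\]
when $z$ and $w$ are both large.
For small $\alpha>0$, the set where this function exceeds $\alpha$ has measure at least a multiple of $\alpha^{-1}\log(1/\alpha)$.
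This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} A.B. Aleksandrov and V.V. Peller, \emph{Operator Lipschitz functions}, Russian Math. Surveys 71 (2016), 605--702.

\bibitem{BGS} R. Beals, P.C. Greiner and N.K. Stanton, \emph{$L^p$ and Lipschitz estimates for the $\dbar$-equation and the $\dbar$-Neumann problem}, Math. Ann. 277 (1987), 185--196.

\bibitem{BeS} R. Beals and N.K. Stanton, \emph{The heat equation for the $\dbar$-Neumann problem, I}, Comm. Partial Differential Equations 12 (1987), 351--413.

\bibitem{BoS} H.P. Boas and E.J. Straube, \emph{Sobolev estimates for the $\dbar$-Neumann operator on domains in $\C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991), 81--88.

\bibitem{CCMS} V. Casarino, M.G. Cowling, A. Martini and A. Sikora, \emph{Spectral multipliers for the Kohn Laplacian on forms on the sphere in $\C^n$}, J. Geom. Anal. 27 (2017), 3302--3338.

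\bibitem{ChS} S.-C. Chen and M.-C. Shaw, \emph{Partial Differential Equations in Several Complex Variables}, Amer. Math. Soc. and International Press, 2001.

\bibitem{CS} M. Cowling and A. Sikora, \emph{A spectral multiplier theorem for a sublaplacian on $\mathrm{SU}(2)$}, Math. Z. 238 (2001), 1--36.

\bibitem{DOS} X.T. Duong, E.M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002), 443--485.

\bibitem{FK} G.B. Folland and J.J. Kohn, \emph{The Neumann Problem for the Cauchy--Riemann Complex}, Princeton University Press, 1972.

\bibitem{GS} P.C. Greiner and E.M. Stein, \emph{Estimates for the $\dbar$-Neumann Problem}, Princeton University Press, 1977.

\bibitem{HY} Z. Han and Z. Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993), 231--239.

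\bibitem{H} L. H\"ormander, \emph{Estimates for translation invariant operators in $L^p$ spaces}, Acta Math. 104 (1960), 93--140.

\bibitem{KKW} N. Kalton, P. Kunstmann and L. Weis, \emph{Perturbation and interpolation theorems for the $H^\infty$-calculus with applications to differential operators}, Math. Ann. 336 (2006), 747--801.

\bibitem{KST} C.E. Kenig, R.J. Stanton and P.A. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. 46 (1982), 28--44.

\bibitem{KW} C. Kriegler and L. Weis, \emph{Spectral multiplier theorems via $H^\infty$ calculus and $R$-bounds}, Math. Z. 289 (2018), 405--444.

\bibitem{Ma} A. Martini, \emph{Joint functional calculi and a sharp multiplier theorem for the Kohn Laplacian on spheres}, Math. Z. 286 (2017), 1539--1574.

\bibitem{MM} A. Martini and D. M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on $2$-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

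\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.

\bibitem{Me} G. M\'etivier, \emph{Spectral asymptotics for the $\dbar$-Neumann problem}, Duke Math. J. 48 (1981), 779--806.

\bibitem{MRS} D. M\"uller, F. Ricci and E.M. Stein, \emph{Marcinkiewicz multipliers and multi-parameter structure on Heisenberg (-type) groups, I}, Invent. Math. 119 (1995), 199--233.

\bibitem{MS} D. M\"uller and E.M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994), 413--440.

\bibitem{PS} D.H. Phong and E.M. Stein, \emph{Estimates for the Bergman and Szeg\"o projections on strongly pseudo-convex domains}, Duke Math. J. 44 (1977), 695--704.

\bibitem{SS} A. Seeger and C.D. Sogge, \emph{On the boundedness of functions of (pseudo-) differential operators on compact manifolds}, Duke Math. J. 59 (1989), 709--736.

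\bibitem{S1} E.M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\bibitem{S2} E.M. Stein, \emph{Boundary Behavior of Holomorphic Functions of Several Complex Variables}, Princeton University Press, 1972.

\bibitem{Str} E.J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Mathematical Society, 2010.

\bibitem{St} B. Street, \emph{The $\Box_b$ heat equation and multipliers via the wave equation}, Math. Z. 263 (2009), 861--886.

\bibitem{Xu} X. Xu, \emph{Gradient estimates for the eigenfunctions on compact manifolds with boundary and H\"ormander multiplier theorem}, Forum Math. 21 (2009), 455--476.

\end{thebibliography}

\end{document}
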